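# Canonical and terminal singularities of upper cluster algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Benito, Muller, Rajchgot and Smith proved that locally acyclic cluster algebras have canonical singularities in characteristic zero and are strongly F-regular in characteristic $p$. We strengthen "canonical" to "terminal", and we replace local acyclicity by a necessary and sufficient condition. In characteristic zero, an upper cluster algebra is finitely generated with canonical singularities if and only if one of its elements contains a Laurent monomial that is negative in every mutable variable. In full rank the singularities are then terminal. In characteristic $p$ the same condition characterizes strong F-regularity.

## 1. Introduction

Let $\tilde B=(b_{ik})$ be an $N\times n$ integer matrix with columns $b_k$. Assume that its top $n\times n$ block $B$ is skew-symmetrizable: $d_ib_{ik}=-d_kb_{ki}$ with $d_i\in\mathbb Z_{>0}$. As in [BMRS], exchange matrices have no zero column. The initial cluster is $x_1,\dots,x_N$, and its first $n$ variables are mutable. The exchange relations are
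$$x_kx_k'=P_k=x^{[-b_k]_+}(1+\hat y_k),\qquad \hat y_k=x^{b_k}.$$

Fix a field $\Bbbk$ and a set $J$ of frozen indices. For a seed $\Sigma$, let $L_\Sigma^J$ be the ring of Laurent polynomials in its cluster in which the $x_j$, $j\in J$, are not inverted. Put
$$U^J=\bigcap_\Sigma L^J_\Sigma,\qquad U=U^{\emptyset}.$$
Thus $U$ is the upper cluster algebra, and the $U^J$ are its partial compactifications.

We expand elements in the initial cluster. For $w\in\mathbb R^N$, put $w(\sum c_ax^a)=\min\{\langle w,a\rangle:c_a\neq0\}$. Call $a\in\mathbb Z^N$ *negative* if $a_1,\dots,a_n<0$. We say that $U$ has

* a *negative monomial* if a negative exponent occurs in some element of $U$;
* a *negative vertex* if a negative exponent is a vertex of the Newton polytope of some element;
* *enough global functions* (EGF) if no nonzero $w\in\mathbb R^N$ is nonnegative on $U$.

### Previous results

* Locally acyclic cluster algebras are finitely generated and equal to $U$ [Mu]. They are strongly F-regular in characteristic $p$ and canonical in characteristic zero [BMRS, Theorems 4.6 and 4.8]. Their singularities are known explicitly in finite type [BFMS] and for star quivers [FS].
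* In general $U$ need not be finitely generated [Sp]. Deciding when it is finitely generated is Problem 1.27 of [BFZ]. Gross, Hacking, Keel and Kontsevich prove finite generation of algebras of theta functions when there are enough global monomials [GHKK, §8]. This applies to $U$ when the two algebras agree, for example with principal coefficients and a reddening sequence.
* Cheung, Magee, Mandel and Muller study EGF, for integral weights. They show that for theta functions it survives specialization of coefficients. By an argument of Keel, they show that a log Calabi–Yau variety with maximal boundary and EGF is canonical [CMMM]. To apply this to $\operatorname{Spec}U$, one must first know that $U$ is finitely generated.
* Fei proves that a negative *vertex* implies finite generation for upper Laurent phenomenon algebras, whose exchange polynomials are irreducible [Fei].

### New results

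**Theorem A.** *Let $\operatorname{char}\Bbbk=0$. For arbitrary $\tilde B$ and $J$, the following are equivalent.*

1. *$U^J$ is finitely generated and has Gorenstein canonical singularities.*
2. *$U^J$ is finitely generated and has rational singularities.*
3. *$U$ has EGF.*
4. *$U$ has a negative monomial.*

The discrepancy estimate in (3)⇒(1) is the observation of Keel mentioned above. The main new point is that finite generation is a conclusion. It requires no assumption on rank, coprimality or theta bases.

**Theorem B.** *Let $\operatorname{char}\Bbbk=0$.*

1. *Every locally acyclic cluster algebra has terminal singularities.*
2. *If $\tilde B$ has rank $n$ and $U$ has a negative monomial, then $\operatorname{Spec}U$ is terminal, and its singular locus has codimension at least four.*

**Theorem C.** *Let $\Bbbk$ be F-finite of characteristic $p$, and let $J$ be arbitrary.*

1. *$U^J$ is strongly F-regular if and only if $U$ has a negative monomial. As in [BMRS, §5], strong F-regularity here means the splitting condition, without a finiteness assumption.*
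2. *If $U$ has a negative vertex, then $U^J$ is also finitely generated and Gorenstein.*
3. *If $U$ has a negative monomial over $\mathbb Q$, then for all but finitely many $p$ the ring $U^J$ is finitely generated, Gorenstein and strongly F-regular.*

**Theorem D.**

1. *In characteristic zero, having a negative monomial is preserved by deleting frozen rows of $\tilde B$.*
2. *Suppose that $B$ has a reddening sequence, or comes from a quiver with a nondegenerate Jacobi-finite potential over $\mathbb C$. This includes all connected mutation-finite quivers. Then, for arbitrary frozen rows, $U$ has a negative monomial in characteristic zero. If $\tilde B$ has rank $n$, then $U$ has a negative vertex over every field.*
3. *Take a connected quiver with three vertices, all mutable, and edge multiplicities $a,b,c$. Put $C=a^2+b^2+c^2\mp abc$, with the minus sign when the quiver is an oriented cycle. The conditions of Theorem A hold if and only if $C>0$.*

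Theorem B(1) strengthens the conclusion of [BMRS] under the same hypothesis. Theorems A and C(1) give the exact hypotheses for its two conclusions. Theorem D(2) shows, for example, that the upper cluster algebras of closed punctured surfaces and of $X_7$ are finitely generated and canonical for all geometric coefficients, inverted or not.

**Sharpness.** The Markov algebra $\Bbbk[x,y,z,M]/(xyzM-x^2-y^2-z^2)$ of [BMRS, §5.2] is singular along a curve. So the rank hypothesis in B(2) cannot be dropped.

In characteristic 2 this algebra has no negative monomial. One would require an odd multinomial coefficient $\binom{d}{i,j,l}$ with $i,j,l<d/2$, but oddness forces one of $i,j,l$ to contain the leading binary digit of $d$. So exceptional primes do occur in C(3).

We do not prove the converse of D(1), and we do not characterize finite generation when EGF fails.

## 2. Preliminaries

The ring $U^J$ is normal. It is obtained from its version over the prime field by extension of scalars, as one sees by expanding coefficients in a basis of $\Bbbk$. In characteristic zero we may therefore take $\Bbbk=\mathbb C$.

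**Lemma 1.** *The following valuations do not depend on the cluster used to define them:*

* *the order along a frozen variable $x_j$;*
* *the $p$-adic Gauss valuation, over $\mathbb Q$;*
* *the order along $x_j=1$, for a frozen $j$ whose row can be deleted without creating a zero column.*

*Proof.* Nonzero columns stay nonzero under mutation. In each case $P_k$ has a nonzero residue that does not involve $x_k$. So $x_k'$ has value zero, and replacing the residue of $x_k$ by that of $x_k'$ preserves algebraic independence. The valuation therefore has the same description in the mutated cluster. ∎

Put $Z=\prod_{j\in J}x_j$, and let $m_\Sigma$ be the product of the mutable variables of $\Sigma$. By Lemma 1 and the Laurent phenomenon, $U^J$ contains all cluster variables, $U^J[Z^{-1}]=U$, and $U^J[m_\Sigma^{-1}]=L^J_\Sigma$. We call the open sets $\operatorname{Spec}L_\Sigma^J$ *charts*.

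**Lemma 2.** *If $U^J$ is Noetherian and equals $\bigcap_{\Sigma\in\mathcal T}L_\Sigma^J$, then the charts in $\mathcal T$ cover $\operatorname{Spec}U^J$ outside codimension two.*

*Proof.* Suppose a height-one prime $\mathfrak p$ contains $m_\Sigma$ for every $\Sigma\in\mathcal T$. There is a rational function $g\notin U^J$ with $g\mathfrak p\subseteq U^J$. Then $g\in U^J[m_\Sigma^{-1}]$ for all $\Sigma\in\mathcal T$, a contradiction. ∎

Mutation preserves $\Omega=\bigwedge_i d\log x_i$ up to sign. Hence $\eta=Z\Omega$ is regular and nowhere zero on every chart. If $U^J$ is finitely generated, Lemma 2 shows that $\eta$ freely generates its canonical module. The discrepancy of a divisorial valuation $v$ centered on $\operatorname{Spec}U^J$ is then $\operatorname{ord}_v\eta$.

From here through Section 4, $\Bbbk=\mathbb C$, and divisorial valuations have value group $\mathbb Z$. Smooth varieties are terminal, which gives the following fact.

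> (∗) If a top form is regular on a smooth variety $W$ and has order zero along a divisorial valuation $v$ centered on $W$, then $v$ is a prime divisor of $W$.

For primitive $w\in\mathbb Z^N$, *adapted coordinates* $(t,z)=(t,z_1,\dots,z_{N-1})$ are a basis of the group of Laurent monomials with $w(t)=1$ and $w(z_i)=0$. For irreducible $f\in\mathbb C[z^{\pm1}]$ and real $\mu>0$, define the valuation
$$v_\mu\Big(\sum_j t^jg_j(z)\Big)=\min_j\big(\mu j+\operatorname{ord}_f g_j\big).\tag{1}$$
For integral $\mu$, this is the divisor $f=0$ in the torus with coordinates $s=t/f^\mu$ and $z$. In that case $\operatorname{ord}_{v_\mu}\Omega=0$, because $\Omega=\pm\, d\log s\wedge\bigwedge d\log z_i$.

**Lemma 3.** *Let $v$ be divisorial, and put $A(v)=1+\operatorname{ord}_v\Omega$.*

1. *$A(v)\ge0$, with equality exactly when $v$ is the monomial valuation of a primitive weight.*
2. *Suppose $A(v)=1$. Either $v$ is a prime divisor of the initial torus, or $(v(x_i))_i=mw$ with $w$ primitive and $m\geq1$, and $v=v_m$ for some $f$ in coordinates adapted to $w$.*

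*Proof.* If all $v(x_i)=0$, then $v$ is centered on the torus. So $A(v)\ge1$, and (∗) applies in case of equality.

Otherwise write $(v(x_i))_i=mw$. The center of $v$ on $V=\operatorname{Spec}\mathbb C[t,z^{\pm1}]$ lies in $t=0$. Choose regular parameters $t,f_1,\dots,f_r$ at its generic point. The log discrepancy of $v$ over $V$ is $A(v)+m$. It is at least $v(t)+\sum v(f_i)$, since normal crossing pairs are log canonical. Thus
$$A(v)\ge\sum v(f_i)\ge r.$$
If $r=0$, then $v=\operatorname{ord}_t$ and $A(v)=0$. This proves part 1.

If $A(v)=1$, then $r=1$, the center is $\{t=f=0\}$ with $f$ irreducible, and $v(f)=1$. So $v$ is centered on the torus with coordinates $(t/f^m,z)$. By (∗), it is the divisor $f=0$ there. ∎

We use two standard structures [GSV, FG, BZ]. First, there is a 2-form $\omega$ that has constant coefficients in the logarithmic coordinates of every cluster and satisfies $\iota_{x_k\partial_{x_k}}\omega=d_k^{-1}d\log\hat y_k$ for $k\le n$.

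Second, if $\tilde B$ has rank $n$, there is a rational skew form $\Lambda$ with $\Lambda(b_k,a)=d_ka_k$. For any such $\Lambda$, the Poisson bracket $\{x^a,x^{a'}\}=\Lambda(a,a')x^{a+a'}$ is log-canonical in every cluster, so it preserves $U$.

For $w$ supported on the mutable indices, put $\beta(w)=\sum_k w_kb_k/d_k$. Then
$$\iota_w\omega=d\log x^{\beta(w)},\qquad \beta(w)_i=-\langle w,b_i\rangle/d_i\quad(i\le n),\qquad \Lambda(\beta(w),a)=\langle w,a\rangle.\tag{2}$$

We also use four published theorems.

* **Finite generation** [BCHM, Theorem 1.2]. Let $W\to\operatorname{Spec}R$ be a projective birational morphism of varieties, and let $(W,\Delta)$ be klt with $\Delta$ rational. Then $\bigoplus_m H^0(W,\lfloor m(K_W+\Delta)\rfloor)$ is a finitely generated $R$-algebra. The bigness hypothesis is automatic for a birational morphism.
* **Constant terms** [DK]. If the Newton polytope of a complex Laurent polynomial contains $0$, then some positive power of it has nonzero constant term.
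* **Forms** [GKKP, Theorem 1.4]. On a klt variety, a differential form that is regular on the smooth locus is regular on every resolution.
* **Vector fields** [GKK, Corollary 4.7]. A normal variety has a log resolution to which all its vector fields lift, tangent to every exceptional divisor.

## 3. Proof of Theorem A

EGF says that $0$ is interior to the convex hull of all exponents occurring in $U$. Finitely many exponents suffice for this. Taking a general linear combination, EGF is equivalent to the existence of $F\in U$ with $0$ in the interior of its Newton polytope. Put $\Pi=x_1\cdots x_N$.

**(4)⇒(3).** A weight that is nonnegative on $U$ has nonnegative mutable coordinates and zero frozen coordinates. If it also pairs nonnegatively with a negative exponent, it is zero.

**(3)⇒(4).** For large $r$, the Newton polytope of $\Pi F^r$ contains $0$. By [DK], some $(\Pi F^r)^m$ has nonzero constant term. So $\Pi^{-m}$ occurs in $F^{rm}$.

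**(3)⇒(1).** Choose $r$ with $Z^rF\in U^J$. Let $R\subseteq U^J$ be generated by $Z^rF$, the $x_i$, and the inverses of the frozen variables outside $J$.

We claim that
$$\operatorname{ord}_v\eta\ge0\quad\text{for every divisorial $v$ that is nonnegative on }R.\tag{3}$$
Indeed, $1+\operatorname{ord}_v\eta=A(v)+v(Z)$ is a sum of two nonnegative integers. If both vanish, then $v$ is a nonzero weight by Lemma 3, and $v(Z^rF)=v(F)<0$. This is impossible.

Let $W\to\operatorname{Spec}R$ be a projective resolution. By (3), the divisor $K_W=\operatorname{div}\eta$ is effective.

Let $\mathcal V$ be the set of valuations given by the prime divisors of all the charts, so that $U^J=\bigcap_{v\in\mathcal V}\mathcal O_v$. Each $v\in\mathcal V$ is nonnegative on $R$, hence centered on $W$, and has $\operatorname{ord}_v\eta=0$. By (∗), *every member of $\mathcal V$ is a prime divisor of $W$.*

Conversely, $W$ and the initial chart share a dense open set. So only finitely many prime divisors of $W$ lie outside $\mathcal V$. Let $G$ be their sum. Then
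$$U^J=H^0(W\setminus G,\mathcal O_W),\qquad \operatorname{Supp}K_W\subseteq G.$$

For small rational $\epsilon>0$, the pair $(W,\epsilon G)$ is klt. The divisor $K_W+\epsilon G$ is effective with support exactly $G$. Hence
$$U^J=\bigcup_{m\geq 0} H^0\big(W,\lfloor m(K_W+\epsilon G)\rfloor\big).$$
This is a quotient of the corresponding direct sum, which is finitely generated by [BCHM]. So $U^J$ is finitely generated.

Its canonical module is generated by $\eta$, and (3) says that its singularities are canonical. Canonical singularities are rational, hence Cohen–Macaulay [KM, Theorem 5.22]. So $U^J$ is Gorenstein. The same citation gives **(1)⇒(2)**.

**(2)⇒(3).** Rational singularities with Cartier canonical divisor are canonical [KM, Corollary 5.24]. Consider the weights that vanish on the frozen coordinates and are nonnegative on a finite generating set of $U^J$. They form a rational polyhedral cone. If EGF fails, this cone is nonzero, so it contains a primitive lattice point. The corresponding valuation is centered on $\operatorname{Spec}U^J$ and has discrepancy $-1$, a contradiction. ∎

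## 4. Proof of Theorem B

Put $X=\operatorname{Spec}U$. Once $X$ is known to be canonical, we must show that every divisorial valuation $v$ that is nonnegative on $U$ and has $A(v)=1$ is a prime divisor of $X$.

### The locally acyclic case

Terminality is local, and acyclic cluster algebras equal their upper cluster algebras [Mu]. So we may assume that the initial seed is acyclic.

Every nonempty set $S$ of mutable indices on which $B$ is acyclic contains a *sink*, meaning an index $k$ with $b_{ik}\ge0$ for all $i\in S$. The monomial $x^{[-b_k]_+}$ then involves no variable from $S$.

Suppose $w\neq0$ is nonnegative on $U$, and let $k$ be a sink of $\{i:w_i>0\}$. Then $w(x_k')=-w_k<0$, a contradiction. So EGF holds, and $X$ is canonical.

Now let $v$ be as above, and put $S=\{i:v(x_i)>0\}$. We induct on $|S|$, assuming only that the current exchange matrix is acyclic on $S$. If $S$ is empty, then $v$ is centered on a chart, and (∗) applies.

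Otherwise let $k$ be a sink of $S$. By Lemma 3, $v$ has the form (1). The coefficient of $t^0$ in $1+\hat y_k$ is either $1$ or $1+\hat y_k$, and both are squarefree. Hence
$$v(x_k)+v(x_k')=v(1+\hat y_k)\le1,$$
which forces $v(x_k')=0$. Mutation at $k$ therefore replaces $S$ by $S\setminus\{k\}$. It does not change the matrix on this set, since $b_{ik}b_{kj}\le0$ there. This completes the induction. ∎

### The full rank case

By Theorem A, $X$ is canonical. By Lemma 3, we may assume that $v=v_m$ for some primitive $w$ and irreducible $f$. The weight $w$ is supported on the mutable indices, and full rank gives $\beta(w)\neq0$.

By (2), $\langle w,\beta(w)\rangle=0$. So we may choose adapted coordinates $(t,z)=(t,y,z')$ in which $y=x^{\beta(w)/c}$ for some $c\in\mathbb Q_{>0}$.

*Step 1: up to a unit, $f=y-\zeta$ with $\zeta\in\mathbb C^*$.* By (2),
$$\omega=c\,d\log t\wedge d\log y+\omega',$$
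where $\omega'$ involves only $z$. Substitute $t=sf^m$. Modulo forms that are regular along $v$, the form $\omega$ becomes $cm\,f^{-1}df\wedge d\log y$.

By Lemma 2, $\omega$ is regular on the smooth locus of $X$. By [GKKP], it is regular along $v$. So $df\wedge dy$ vanishes along $f=0$. This means that $y$ is constant on that irreducible hypersurface, which proves Step 1.

*Step 2: an extremal valuation.* Expand each member of a finite generating set of $U$ as $\sum t^jg_j$. By EGF, some term with $j<0$ occurs. Let $\lambda$ be the minimum of $\operatorname{ord}_f(g_j)/|j|$ over all such terms of all generators, and let $g$ be a generator attaining it. Then $\lambda\ge m$, the valuation $v_\lambda$ is nonnegative on $U$, and $v_\lambda(g)=0$.

The associated graded ring of the Laurent ring for $v_\lambda$ is $\mathbb C[t^{\pm1},f,z'^{\pm1}]$, with $\deg t=\lambda$ and $\deg f=1$. The initial form $G$ of $g$ has degree zero and contains a negative power of $t$. Hence $\partial_fG\ne0$.

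*Step 3: for nonzero $u\in U$,*
$$v_\lambda(u)\neq0\quad\Longrightarrow\quad v_\lambda(\{g,u\})=v_\lambda(u)-1.\tag{4}$$
By (2), $\{y,t\}=c^{-1}yt$ and $\{y,z'_i\}=0$. Therefore
$$\{g,u\}=c^{-1}y\,(\partial_fg\cdot t\partial_tu-t\partial_tg\cdot\partial_fu)+\cdots,$$
where the omitted terms involve only the derivations $t\partial_t$ and $z_i'\partial_{z_i'}$. These do not lower $v_\lambda$.

Let $H$ be the initial form of $u$, of degree $e$. Euler's identities are
$$\lambda t\partial_tG+f\partial_fG=0,\qquad \lambda t\partial_tH+f\partial_fH=eH.$$
So $v_\lambda(\{g,u\})\geq e-1$, and the component of degree $e-1$ is
$$\frac{\zeta}{c}\,(\partial_fG\cdot t\partial_tH-t\partial_tG\cdot\partial_fH)=\frac{\zeta e}{c\lambda}\,H\,\partial_fG.$$
This is nonzero when $e\neq0$, which proves (4).

*Step 4: $v$ is a divisor of $X$.* If $v_\lambda$ took a nonintegral value on $U\setminus\{0\}$, iterating (4) would produce a negative value. So $\lambda w=(v_\lambda(x_i))_i$ is integral, and $\lambda\in\mathbb Z$. Thus $v_\lambda$ is a divisorial valuation of discrepancy zero.

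By (∗), $v_\lambda$ is a prime divisor on the resolution given by [GKK]. If it were exceptional, the vector field $\{g,\cdot\}$ would be tangent to it and could not lower $v_\lambda$. This contradicts (4) for $u=x_i$ with $w_i>0$. So $v_\lambda$ is a prime divisor of $X$.

In full rank, $U$ is the intersection of the initial Laurent ring and its $n$ neighbors [BFZ, Corollary 1.9]. By Lemma 2, $v_\lambda$ is a divisor in one of these charts. Since each $P_k$ is squarefree, $\lambda w$ is a standard basis vector. Hence $\lambda=m=1$, and $v=v_\lambda$ is a divisor of $X$. So $X$ is terminal.

*Step 5: the singular locus.* The kernel of $\Lambda$ meets the span of the $b_k$ trivially. Choose a linear map $\rho:\mathbb Q^N\to\mathbb Q^r$ that kills the $b_k$ and is an isomorphism on $\ker\Lambda$. Add $r$ isolated frozen variables, and replace $\Lambda$ by the nondegenerate form
$$\big((a,\alpha),(a',\alpha')\big)\longmapsto\Lambda(a,a')+\langle\rho a,\alpha'\rangle-\langle\rho a',\alpha\rangle.$$

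The inverse of the resulting Poisson structure is a symplectic form on every chart of $X\times(\mathbb C^*)^r$. By Lemma 2 it is symplectic on the whole smooth locus, and by [GKKP] it extends to resolutions. So this variety has terminal symplectic singularities. Such a variety is smooth in codimension three [Na, Corollary 1], and hence so is $X$. ∎

## 5. Proof of Theorem C

Fix an additive map $\sigma:\Bbbk\to\Bbbk$ with $\sigma(\alpha^p\beta)=\alpha\sigma(\beta)$ and $\sigma(1)=1$. Put
$$\phi\Big(\sum c_ax^a\Big)=\sum\sigma(c_{pa})x^a.$$
An additive map $\psi$ is *$p^{-e}$-linear* if $\psi(g^{p^e}u)=g\psi(u)$. Strong F-regularity means that each nonzero element is sent to $1$ by such a map, for some $e\geq1$.

By [BMRS, Theorems 3.7 and 3.8, and §4.1], $\phi$ preserves $U$. Moreover, over $\mathbb F_p$, every $p^{-e}$-linear map of $U$ has the form $\phi^e(s\,\cdot)$ with $s\in U$.

**Part 1.** Suppose $U$ has a negative monomial. After multiplying by a monomial of $U$ and a scalar, we obtain $s\in U$ in which $\Pi^{-1}$ has coefficient $1$. For large $e$, the map $\psi=\phi^e(s\,\cdot)$ sends $\Pi$ to $1$. It also preserves $U^J$, because all exponents in $s$ exceed $-p^e$.

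Let $0\ne u\in U^J$, scaled so that some $x^a$ has coefficient $1$. For large $q=p^{e'}$, the monomial $\Pi^qx^{-a}$ lies in $U^J$, and the exponents of $u$ are distinct modulo $q$. Hence $\phi^{e'}(\Pi^qx^{-a}u)=\Pi$. Composing with $\psi$ sends $u$ to $1$.

Conversely, suppose a $p^{-e}$-linear map of $U^J$ sends $\Pi$ to $1$. Localize it to $U$. Using an $\mathbb F_p$-linear retraction $\Bbbk\to\mathbb F_p$, we get such a map over $\mathbb F_p$. Thus $\phi^e(s\Pi)=1$ for some $s\in U$, and $\Pi^{-1}$ occurs in $s$.

Whenever $U^J$ is finitely generated and strongly F-regular, it is Cohen–Macaulay with free canonical module, hence Gorenstein. This gives the Gorenstein assertions in the remaining parts.

**Part 2.** The idea of shrinking Newton polytopes with $\phi$ is due to Fei [Fei]. The version below allows reducible exchange polynomials.

We may take $\Bbbk=\mathbb F_p$. Order exponents by a weight with rationally independent coordinates that exposes the negative vertex. Let $\ell(u)$ be the least exponent of $u$. The monoid $\ell(U\setminus 0)$ contains the standard basis vectors $\mathbf e_i$, the negatives of the frozen ones, and a negative vector. So it equals $\mathbb Z^N$.

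For $w\in\mathcal W=\{\pm\mathbf e_1,\dots,\pm\mathbf e_N\}$, define
$$h_w(a)=\max\{w(u):u\in U,\ \ell(u)=a\}\le\langle w,a\rangle.$$
This function is integer-valued and superadditive. Applying $\phi$ gives $h_w(pa)=ph_w(a)$. For $q=p^e>r\geq1$ we then have
$$qh_w(a)=h_w(qa)\ge h_w(ra)+(q-r)h_w(a).$$
Hence $h_w(ra)=rh_w(a)$ for all $r\geq1$.

*Each $h_w$ is a minimum of finitely many integral linear forms.* This is a version of Thurston's lemma on integral norms [Th]. By homogeneity and superadditivity, $h_w$ extends to a concave, positively homogeneous, Lipschitz function on $\mathbb R^N$. Let $\xi$ be a point of differentiability, and choose lattice points $a_r=r\xi+O(1)$. The integers $h_w(a_r+\mathbf e_i)-h_w(a_r)$ converge to $\partial_ih_w(\xi)$. So the gradients are integral and bounded, hence finite in number. Points of differentiability are dense, so $h_w$ is the minimum of these linear forms.

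*For each $a$, one element attains all the maxima $h_w(a)$.* Suppose $\ell(u)=\ell(u')=a$ and $w_0(u')>w_0(u)$ for some $w_0\in\mathcal W$. Put $u''=\phi^e(u^{q-1}u')$ with $q=p^e$. Then $\ell(u'')=a$, and
$$w(u'')\ge w(u)+\frac{w(u')-w(u)}q\qquad(w\in\mathcal W).$$
For large $q$, integrality gives $w(u'')\ge w(u)$ for all $w\in\mathcal W$, with strict inequality for $w_0$. The values are bounded above, so repeating this proves the claim.

Let $V_d\subset U^J$ be the finite-dimensional space of elements supported in $[-d,d]^N$. By the second claim,
$$\ell(V_d\setminus0)=\{a: h_w(a)\ge-d\ \ (w\in\mathcal W),\quad h_{\mathbf e_j}(a)\ge0\ \ (j\in J)\}.$$
By the first claim and Gordan's lemma, the pairs $(a,d)$ with $a\in\ell(V_d\setminus0)$ form a finitely generated monoid. Choose elements representing its generators. Their products realize every least exponent of every $V_d$, so they span $V_d$. These elements therefore generate $U^J$.

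**Part 3.** By Theorem A, $U^J_{\mathbb Q}$ is finitely generated. By Lemma 2, finitely many charts, indexed by $\mathcal T$, cover its spectrum outside codimension two. By Lemma 1, we can scale its generators to have integer coefficients in every cluster. Let $S$ be the ring generated over $\mathbb Z$ by these generators, the cluster variables of $\mathcal T$, and the inverses of the frozen variables outside $J$.

The generic fiber of $S$ is geometrically integral and normal. So for all but finitely many $p$, the ring $S/pS$ is a normal domain, and the charts in $\mathcal T$ still cover its spectrum outside codimension two. Hence
$$S/pS=\bigcap_{\Sigma\in\mathcal T}L^J_{\Sigma,\mathbb F_p}\supseteq U^J_{\mathbb F_p}.$$
The reverse inclusion holds because elements of $S$ have integer coefficients in every cluster. So $U^J_{\mathbb F_p}$ is finitely generated. A negative monomial in an integral element survives modulo almost every $p$, and Part 1 applies. ∎

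## 6. Proof of Theorem D

**Part 1.** It suffices to delete one frozen variable $y$. Let $\hat U$ and $U$ be the algebras before and after the deletion, and write $x$ for the remaining initial variables. By Lemma 1, setting $y=1$ defines a map $\rho:\hat U\to U$ with kernel $(y-1)\hat U$. By Theorem A, $\hat U$ is finitely generated and canonical.

Suppose $U$ fails EGF. The weights that are nonnegative on the finitely generated ring $\rho(\hat U)$ then form a nonzero rational polyhedral cone. Choose a primitive $w$ in it. This weight vanishes on the frozen coordinates.

Take adapted coordinates $(t,z)$, put $y=1+t^ms$, and let $v=\operatorname{ord}_t$ in the coordinates $(t,z,s)$. Each generator of $\hat U$ has the form $g=\rho(g)+(y-1)g'$ with $g'$ a Laurent polynomial. So for large $m$, the valuation $v$ is nonnegative on $\hat U$. By Lemma 2 and [GKKP], the 2-form of $\hat U$ is regular along $v$.

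Write this form as $\omega_0+d\log y\wedge\alpha$, where $\omega_0$ and $\alpha$ are constant logarithmic forms in $x$. The second term is regular along $v$, because $dy=t^mds+mst^{m-1}dt$. Hence $\omega_0$ is regular along $v$, which means that $\iota_w\omega_0=0$. By (2), $\langle w,b_i\rangle=0$ for every mutable $i$.

Thus $w$, together with $\deg y=0$, makes all exchange relations homogeneous and grades $\hat U$. By EGF, $\hat U$ contains a nonzero homogeneous element of negative degree. Divide it by the largest possible power of $y-1$, and apply $\rho$. The result is a nonzero element of $\rho(\hat U)$ on which $w$ is negative, a contradiction. ∎

**Part 2.** We construct an element
$$x^gF(\hat y)\in U,\qquad F\in\mathbb Z[y_1,\dots,y_n],\quad F(0)=1,\quad g_1=\dots=g_n=-1.\tag{5}$$
In full rank, $g$ is then a vertex with coefficient $1$, and this persists over every field by Lemma 1. For general $\tilde B$, append an identity matrix of frozen rows and apply Part 1.

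Suppose first that there is a reddening sequence. The matrix $\mathsf C$ of $c$-vectors at its last seed has nonpositive entries. The matrix $\mathsf G$ of $g$-vectors is unimodular, and
$$\mathsf G^{-1}=D^{-1}\mathsf C^TD,\qquad D=\operatorname{diag}(d_i),$$
by [NZ] and sign coherence [GHKK]. So $(-1,\dots,-1)$ is the $g$-vector of a cluster monomial. The separation formula [FZ, Corollary 6.3] gives (5), since $F$-polynomials have constant term $1$ [GHKK].

Suppose next that there is a nondegenerate Jacobi-finite potential. By [DWZ, Proposition 3.1 and Lemma 5.2], each finite-dimensional module $M$ over the Jacobian algebra has a Laurent polynomial $x^{g_M}F_M(\hat y)$ with $F_M(0)=1$. Up to a frozen monomial, it is unchanged when the seed and the decorated module are mutated together. So it lies in $U$. Its $g$-vector is
$$(g_M)_i=\dim\operatorname{Ext}^1(S_i,M)-\dim\operatorname{Hom}(S_i,M),$$
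where the $S_i$ are the simple modules [DWZ, §10]. Taking $M$ to be the sum of the indecomposable injectives gives (5).

Finally, a connected mutation-finite quiver has a reddening sequence unless it comes from a once-punctured closed surface or is of type $X_7$ [Mi]. These exceptions have nondegenerate Jacobi-finite potentials [LF, La1, La2]. ∎

**Part 3.** The number $C$ is invariant under mutation [BBH]. If the mutation class contains an acyclic quiver, then $C>0$, and $U$ is canonical by Theorem B.

Otherwise, choose a representative with $a+b+c$ minimal and $a\le b\le c$. One mutation replaces $c$ by $ab-c$, so $b\le c\le ab/2$ and $a\ge2$. The exchange polynomials are
$$P_1=x_2^c+x_3^b,\qquad P_2=x_3^a+x_1^c,\qquad P_3=x_1^b+x_2^a,$$
and the weight $(a,b,c)$ grades $U$.

*Case $a\ge3$.* As a function of $c$, the number $C$ decreases on $[b,ab/2]$. So $C\le a^2-(a-2)b^2\le0$.

Write a nonzero homogeneous element of $U$ as $u=Q/(x_1^ix_2^jx_3^l)$, where $Q$ is a polynomial of weighted degree $d$ that is divisible by no variable. If $i>0$, the Laurent property after mutation at $1$ forces $P_1^i$ to divide $Q|_{x_1=0}$. Thus $i\le d/(bc)$, which also holds when $i\le0$. Likewise $j\le d/(ac)$ and $l\le d/(ab)$. Hence
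$$\deg u=d-ai-bj-cl\ge-\frac{dC}{abc}\ge0,$$
and EGF fails.

*Case $a=2$.* Here $c=b$ and $C=4$. Every seed is cyclic, so its exchange polynomials are pairwise coprime. Hence $U$ is the intersection of the initial Laurent ring and its three neighbors [BFZ, Corollary 1.7].

Let $T_b$ be the polynomial with $T_b(s+s^{-1})=s^b+s^{-b}$, and put
$$u=\frac{x_1^b+x_2^2+x_3^2}{x_2x_3}=\frac{x_2+x_2'}{x_3}=\frac{x_3+x_3'}{x_2},\qquad u'=\frac{T_b(u)+2}{x_1}.$$
The numerator of $u'$ is polynomial in $x_1$ and equals $P_1^2/(x_2x_3)^b$ at $x_1=0$. So both $u$ and $u'$ lie in all four Laurent rings.

The monomial $x_1^{-1}$ occurs in $u'$, and $x_1^b/(x_2x_3)$ occurs in $u$. A weight that is nonnegative on $x_1,x_2,x_3,u,u'$ must therefore vanish. So EGF holds. ∎
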